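\documentclass[11pt,twoside]{article}

\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}{Conjecture}
\newtheorem{problem}{Problem}

\newenvironment{proof}{\paragraph{\it Proof.}}{$\square$\vskip0.4cm}
\newenvironment{remark}{\paragraph{\it Remark.}}{\vskip0.4cm}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\calO}{{\cal O}}
\newcommand{\calI}{{\cal I}}
\newcommand{\bpi}{{\boldsymbol\pi}}
\newcommand{\rank}{\mathop{\rm rank}\nolimits}
\newcommand{\td}{\mathop{\rm td}\nolimits}
\newcommand{\tr}{\mathop{\rm tr}\nolimits}
\newcommand{\Aut}{\mathop{\rm Aut}\nolimits}

\begin{document}

\title{\bf Boundedness of symplectic automorphism groups\\ of hyperk\"ahler manifolds}
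\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By a theorem of Mukai, a finite group of symplectic automorphisms of a K3
surface has at most $960$ elements. We prove that a finite group of
symplectic automorphisms of an irreducible compact hyperk\"ahler manifold
has order bounded by an explicit function of the dimension alone. Nothing
is assumed about the deformation type or the Betti numbers. We also bound,
in every dimension, the number of isolated singular points of a compact
hyperk\"ahler orbifold and the orders of their local groups. The proofs
rest on the fact that the integrands of the holomorphic Lefschetz formula
are pointwise non-negative for a hyperk\"ahler metric, and are
log-convex functions of the angles of rotation.
\end{abstract}

\section{Introduction}

An automorphism of a K3 surface is called symplectic if it fixes the
holomorphic $2$-form. Nikulin \cite{nikulin} showed that a non-trivial
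symplectic automorphism of finite order has order at most $8$ and at most
$8$ fixed points. Mukai \cite{mukai} then classified the finite groups of
such automorphisms. The largest has order $960$.

The analogues of K3 surfaces in complex dimension $2n$ are the irreducible
compact hyperk\"ahler manifolds. Their symplectic automorphisms are well
understood for several of the known deformation types, where lattice theory
and the Torelli theorem apply (see for example \cite{mongardi},
\cite{hohn-mason} and \cite{kmo}). The groups grow with the dimension:
the generalised Kummer variety of dimension $2n\geq 4$ has a faithful
symplectic action of $(\Z/(n+1))^4$.

Within any one deformation type the finite groups have bounded order.
Indeed, the kernel of the action of $\Aut(X)$ on $H^2(X,\Z)$ is finite
\cite[Proposition 9.1]{huybrechts} and invariant under deformation
\cite{hassett-tschinkel}, and finite subgroups of $GL(b_2,\Z)$ have bounded
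order. But the deformation types have not been classified, and this
argument gives no estimate for the kernel. So one is left with the
following.

\begin{problem}
Can the order of a finite group of symplectic automorphisms of an
irreducible compact hyperk\"ahler manifold be bounded, effectively, in
terms of the dimension?
\label{problem}
\end{problem}

We answer this in the affirmative.

\begin{theorem}
Let $X$ be an irreducible compact hyperk\"ahler manifold of complex
dimension $2n$, let $G$ be a finite group of symplectic automorphisms of
$X$, and put
$$M=32\,n^{5/2}\,2^n.$$
Then every element of $G$ of prime power order has order at most $M$, and
every Sylow subgroup of $G$ has order at most $M^{15n^2}$. In particular
$$|G|\leq M^{15n^2M}.$$
Moreover\footnote{This last assertion, and nothing else in the paper, uses a
theorem which depends on the classification of finite simple groups.}
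$\log|G|$ is bounded by a polynomial in $n$.
\label{main}
\end{theorem}

If $G$ is any finite group of automorphisms, its image in
$GL(H^{2,0}(X))$ is cyclic of some order $m$. Since $G$ acts on
$H^2(X,\Q)$, we have $\varphi(m)\leq b_2(X)$, where $\varphi$ is Euler's
function. This gives:

\begin{corollary}
The group of automorphisms of $X$ acting trivially on $H^2(X,\Z)$ has order
at most $M^{15n^2M}$. The order of an arbitrary finite group of
automorphisms of $X$ is effectively bounded in terms of $n$ and $b_2(X)$.
\end{corollary}

The closest earlier result that we know of comes from birational geometry.
Engel, Filipazzi, Greer, Mauri and Svaldi \cite{efgms} showed that the
hyperk\"ahler SYZ conjecture implies that there are finitely many
deformation types with $b_2\geq 5$ in each dimension; for recent work
establishing that conjecture see \cite{openai} and \cite{engel-mauri}. That
route gives the existence of a bound when $b_2\geq5$. It provides no value
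for the bound, and it does not apply when $b_2\leq 4$. Our proof is
independent of it.

We follow Nikulin in using the holomorphic Lefschetz formula. For a
symplectic automorphism $g$ of finite order it reads
$$n+1=\sum_F\ell(F,g),$$
the sum being over the components $F$ of the fixed locus. An isolated fixed
point contributes a positive number, which is large if $g$ rotates some
direction by a small angle. For K3 surfaces there are no other components.
In dimension four there can be fixed surfaces, and the formula was
exploited in that case by Camere \cite{camere} and Mongardi
\cite{mongardi}. In general $\ell(F,g)$ is a combination of many
characteristic numbers of $F$ and its normal bundle, none of which is
known. The main point of this paper is that these terms nevertheless behave
like the contributions of points. A first consequence is the following.

\begin{theorem}
Let $X$ be as in Theorem~\ref{main} and let $g\neq1$ be a symplectic
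automorphism of finite order.
\begin{enumerate}
\item Every $\ell(F,g)$ is either $0$ or at least $4^{-n}$. The second
alternative holds if $\chi(F,\calO_F)\neq0$, for example if $F$ is a point.
Hence there are at most $4^n(n+1)$ components with $\chi(F,\calO_F)\neq 0$.
\item If $g$ has prime order $p$, there are at most $(n+1)\,p^{2n/(p-1)}$
such components.
\item If $g$ has prime order $p$ and has an isolated fixed point, then
$p\leq Cn^{3/2}\log(2n)$, where $C$ is an absolute constant.
\end{enumerate}
\label{fixed}
\end{theorem}

For $n=1$ and $p=2,3,5,7$ the second statement allows $8,6,4,3$ fixed
points, which are exactly Nikulin's numbers. It is also sharp whenever
$p=n+1$ is an odd prime. In that case the translation by a point of order
$p$ of an Abelian surface acts on the generalised Kummer variety with
exactly $p^3$ fixed points, namely the orbits with sum zero. The same
example shows that the third statement is sharp up to a factor of order
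$\sqrt n\log(2n)$.

We have not been able to prove a polynomial bound when all fixed components
have positive dimension, and the constants in Theorem~\ref{main} are surely
far too large. We expect the following.

\begin{conjecture}
The prime power orders of symplectic automorphisms of irreducible compact
hyperk\"ahler manifolds of dimension $2n$ are bounded by a polynomial in
$n$.
\end{conjecture}

Since our inequalities are pointwise, they also apply to orbifolds which are
not global quotients. Fu and Menet \cite{fu-menet} proved that a primitively
symplectic orbifold of dimension four with isolated singularities has at
most $91$ singular points, and they bounded the local groups. We obtain
bounds in all dimensions.

\begin{theorem}
Let $Y$ be a compact hyperk\"ahler orbifold of complex dimension $2n$,
possibly with non-isolated singularities. Then $Y$ has at most
$$2^{2n+1}\chi(Y,\calO_Y)$$
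isolated singular points. The local group at each of them has order at most
$Cn^3\log(2n)\,\chi(Y,\calO_Y)$, where $C$ is an absolute constant.
\label{orbifold}
\end{theorem}

Here $\chi(Y,\calO_Y)=n+1$ if the holonomy group is $Sp(n)$, and
$\chi(Y,\calO_Y)\leq 2^{2n-1}$ in all cases. The bound on the number of
points is attained in every dimension by the quotient of a torus by $\pm1$.
For holonomy $Sp(2)$ it gives $96$, slightly more than the bound of Fu and
Menet.

Two ingredients of the proof are classical. The first is the expression of
the integrand of the Lefschetz formula as a Gaussian integral over the
Fourier modes of a loop. This goes back to L\'evy's stochastic area formula
and underlies the work of Bismut \cite{bismut} and of Atiyah and Witten
\cite{atiyah}. The second is the $SU(2)$-invariance of the curvature, which
is basic in Verbitsky's theory of hyperholomorphic bundles
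\cite{verbitsky}. For $g=1$, positivity of certain characteristic numbers
built from the Todd class was proved by Hitchin and Sawon
\cite{hitchin-sawon} and by Jiang \cite{jiang}, using Rozansky--Witten
theory.

The paper is organised as follows. Section~\ref{background} recalls the
facts we need about hyperk\"ahler manifolds and their automorphisms. In
Section~\ref{lefschetz} we define the Lefschetz form of a fixed component
for arbitrary angles, and determine the denominators of its integrals.
Section~\ref{gaussian} contains three inequalities for Gaussian integrals.
In Section~\ref{positivity} we use them to prove the positivity theorem.
Theorems~\ref{fixed} and \ref{orbifold} are deduced in
Section~\ref{points}, and Theorem~\ref{main} in Section~\ref{proof}.

\section{Hyperk\"ahler manifolds and their automorphisms}
\label{background}

Dimensions and ranks are complex throughout.

\subsection{K3 surfaces}

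We start with the case which serves as our model. Let $g$ be a symplectic
automorphism of order $m>1$ of a K3 surface. At a fixed point $y$ its
eigenvalues are primitive $m$-th roots of unity $e^{\pm i\theta_y}$, and the
Lefschetz formula says that
$$2=\sum_y\frac1{4\sin^2(\theta_y/2)}.$$
Each term is at least its value at the angle $\pi$, which is $1/4$. So there
are between $1$ and $8$ fixed points. After replacing $g$ by a power we may
assume that $\theta_y=2\pi/m$ at one of them. Then
$4\sin^2(\pi/m)\geq1/2$, and so $m\leq8$.

Three properties of the terms were used: they are positive, they are
smallest at the angle $\pi$, and they grow like the inverse square of a
small angle. Theorem~\ref{positive} extends all three to components of any
dimension.

\subsection{Hyperk\"ahler manifolds}
\label{manifolds}

A {\em hyperk\"ahler manifold} is a Riemannian manifold with parallel
orthogonal complex structures $I,J,K$ satisfying the quaternion relations.
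We denote the three K\"ahler forms by $\omega_I,\omega_J,\omega_K$, and we
regard the manifold as a complex manifold by means of $I$. Then
$\sigma=\omega_J+i\omega_K$ is a holomorphic symplectic form.

By an {\em irreducible compact hyperk\"ahler manifold} we mean a simply
connected compact K\"ahler manifold $X$, of dimension $2n$, such that
$H^0(X,\Omega^2)$ is spanned by a symplectic form $\sigma$. By Yau's theorem
each K\"ahler class contains a unique Ricci-flat metric. This metric is
hyperk\"ahler with holonomy $Sp(n)$, and $H^*(X,\calO_X)$ has basis
$1,\bar\sigma,\dots,\bar\sigma^n$ (see \cite{beauville}). An automorphism
$g$ is {\em symplectic} if $g^*\sigma=\sigma$. In that case
\begin{equation}
\sum_q(-1)^q\tr\left(g^*\mid H^q(X,\calO_X)\right)=n+1.
\label{trace}
\end{equation}

A finite group $G$ of symplectic automorphisms fixes some K\"ahler class,
hence the Ricci-flat metric in that class, hence $I$, $J$ and $K$. We always
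give $X$ such a $G$-invariant hyperk\"ahler structure.

\begin{lemma}
If a finite group acts faithfully and symplectically on an irreducible
compact hyperk\"ahler manifold, then it does so on a projective one of the
same dimension.
\label{projective}
\end{lemma}

\begin{proof}
Let $q$ be the Beauville--Bogomolov form, and choose $\alpha\in H^2(X,\Z)$
with $q(\alpha)>0$. The form $q$ is positive definite on the span of
$\omega_I,\omega_J,\omega_K$. After rotating the triple $I,J,K$ we may
therefore assume that $\alpha$ is orthogonal to $\omega_J$ and $\omega_K$,
that is, of type $(1,1)$ for $I$. The group still acts holomorphically and
symplectically. Huybrechts' criterion \cite[Theorem 3.11 and
Erratum]{huybrechts} says that an irreducible compact hyperk\"ahler manifold
with an integral $(1,1)$-class of positive square is projective.
\end{proof}

\subsection{The fixed locus}
\label{locus}

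Let $X$ be any hyperk\"ahler manifold of dimension $2n$, not necessarily
compact. Let $g$ be an isometry of finite order preserving $I,J,K$. We allow
$g=1$. A connected component $F$ of the fixed locus is totally geodesic, and
its tangent spaces are preserved by $I,J,K$. So it is hyperk\"ahler, of some
dimension $2d$.

The differential of $g$ is a parallel automorphism of $TX|_F$. Its
eigenbundles give a parallel orthogonal decomposition
$$TX|_F=TF\oplus N,\qquad N=N_1\oplus\dots\oplus N_r,$$
where $g$ acts on $N_a$ by $e^{i\theta_a(g)}$ with $0<\theta_a(g)<2\pi$. We
write $\theta(g)=(\theta_1(g),\dots,\theta_r(g))$. The form $\sigma$ is
non-degenerate on $TF$ and on $N$, and it pairs the eigenbundle of angle
$\theta$ with that of angle $2\pi-\theta$.

Let $R$ be the curvature of $TX|_F$ and put $x=iR/2\pi$. This is a block
diagonal matrix of $2$-forms on $F$, with blocks $x_0$ on $TF$ and $x_a$ on
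$N_a$. Since $\sigma$ is parallel and $g$-invariant,
\begin{equation}
\tr x_0=0,\qquad \sum_{a=1}^r\tr x_a=0,\qquad
\sum_{a=1}^r(\pi-\theta_a(g))\rank N_a=0.
\label{traces}
\end{equation}

Call a $2$-form $\beta$ on $T_yF$ {\em invariant} if
$\beta(Lu,Lu')=\beta(u,u')$ for $L=I,J,K$. The curvature of a K\"ahler metric
has type $(1,1)$, and our metric is K\"ahler for all three complex
structures. So for $y\in F$ and $v\in T_yX$ the Hermitian product
$\langle xv,v\rangle$ is a real invariant $2$-form on $T_yF$.

\begin{lemma}
If $\beta$ is a real invariant $2$-form on $T_yF$, then $(-1)^d\beta^{2d}$
is a non-negative multiple of the volume form.
\label{pfaffian}
\end{lemma}

\begin{proof}
Since $\beta$ is real of type $(1,1)$ for $I$, we have
$\beta(u,u')=\omega_I(Su,u')$ for a Hermitian endomorphism $S$ of
$(T_yF,I)$. Then $\beta^{2d}=\det_\C(S)\,\omega_I^{2d}$. Now $J$ preserves
$\beta$ and changes the sign of $\omega_I$, so $SJ=-JS$. Hence the
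eigenvalues of $S$ are $\pm s_1,\dots,\pm s_d$ with $s_j$ real, and
$\det_\C(S)=(-1)^d\prod s_j^2$.
\end{proof}

\subsection{Hyperk\"ahler orbifolds}

A {\em hyperk\"ahler orbifold} $Y$ is a connected orbifold with charts
$U/\Gamma$, where $U$ is hyperk\"ahler and the finite group $\Gamma$ acts
faithfully, such that the groups and the changes of chart preserve the
metric and $I,J,K$. A compact K\"ahler orbifold with a holomorphic
symplectic form carries such a structure, by the orbifold version of Yau's
theorem (see \cite{campana}).

If $Y$ is compact, its holomorphic forms are parallel. So
$\chi(Y,\calO_Y)\leq2^{2n-1}$, and $\chi(Y,\calO_Y)=n+1$ when the holonomy
is $Sp(n)$. The local group $\Gamma_y\subset Sp(n)$ at an isolated singular
point $y$ acts freely on $\C^{2n}\setminus\{0\}$.

\section{The Lefschetz form}
\label{lefschetz}

We keep the notation of Subsection~\ref{locus}. It will be important to let
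the angles vary freely, although only the angles $\theta(g)$ come from an
automorphism.

\begin{definition}
For $\theta\in(0,2\pi)^r$ the {\em Lefschetz form} $\Lambda(\theta)$ is the
component of top degree $4d$ of the differential form
$$\det\left(\frac{x_0/2}{\sinh(x_0/2)}\right)
\prod_{a=1}^r\det\left(2\sin\frac{\theta_a-ix_a}2\right)^{-1}$$
on $F$. Let $\bpi=(\pi,\dots,\pi)$. If $F$ is compact we put
$$\ell(F,g)=\int_F\Lambda(\theta(g)),\qquad w(F)=\int_F\Lambda(\bpi).$$
\label{form}
\end{definition}

The number $w(F)$ depends only on $F$ and its normal bundle $N$, and not on
$g$. If $F$ is a point $y$, then $\ell(F,g)=1/\det(1-g\mid T_yX)$ and
$w(F)=4^{-n}$.

From (\ref{traces}) and the identity
$$1-e^{-i\theta-x}=e^{i(\pi-\theta)/2}\,e^{-x/2}\cdot2\sin\frac{\theta-ix}2$$
we see that, for $\theta=\theta(g)$ and for $\theta=\bpi$, the form
$\Lambda(\theta)$ is the top component of
\begin{equation}
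\td(F)\prod_{a=1}^r\det\left(1-e^{-i\theta_a}e^{-x_a}\right)^{-1}.
\label{integrand}
\end{equation}
For $\theta=\theta(g)$ this is the integrand of the holomorphic Lefschetz
formula \cite[Theorem 4.6]{atiyah-singer}. So if $X$ is an irreducible
compact hyperk\"ahler manifold, (\ref{trace}) gives
\begin{equation}
n+1=\sum_F\ell(F,g).
\label{sum}
\end{equation}

For a compact hyperk\"ahler orbifold $Y$, Kawasaki's Riemann--Roch theorem
\cite{kawasaki} states that
\begin{equation}
\chi(Y,\calO_Y)=\sum_F\int_F\Lambda(\theta(g)).
\label{kawasaki}
\end{equation}
Here $F$ runs over the components of the inertia orbifold. Over a chart
$U/\Gamma$ the inertia orbifold is the disjoint union of the $U^g/Z(g)$,
where $g$ runs over representatives of the conjugacy classes of $\Gamma$ and
$Z(g)$ is the centraliser. The integral over $U^g/Z(g)$ means $1/|Z(g)|$
times the integral over $U^g$.

\begin{lemma}
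Let $F$ be compact. Then $4^nw(F)$ is an integer. If $g$ has prime order $p$
and $\zeta=e^{2\pi i/p}$, then $(1-\zeta)^{2n}\ell(F,g)\in\Z[\zeta]$, and
the images of $\ell(F,g)$ under the Galois group of $\Q(\zeta)$ are the
numbers $\ell(F,g^k)$, $0<k<p$.
\label{integral}
\end{lemma}

\begin{proof}
Put $z_a=e^{-i\theta_a}$. For a formal Chern root $\xi$ of $N_a$ put
$u=1-e^{-\xi}$. Then
$$\frac1{1-z_ae^{-\xi}}=\sum_{k\geq0}\frac{(-z_au)^k}{(1-z_a)^{k+1}}.$$
Let $h_{a,k}$ be the complete symmetric polynomial of degree $k$ in the
variables $u$ belonging to $N_a$. It is the Chern character of a virtual
holomorphic bundle, and it has no terms of cohomological degree less than
$2k$. The integral of (\ref{integrand}) over $F$ is therefore
$$\sum_{k_1+\dots+k_r\leq2d}\left(\int_F\td(F)\prod_ah_{a,k_a}\right)
\prod_a\frac{(-z_a)^{k_a}}{(1-z_a)^{k_a+\rank N_a}}.$$
The integrals in brackets are integers by the Hirzebruch--Riemann--Roch
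theorem. Each denominator has at most $2d+\rank N=2n$ factors $1-z_a$.

For $w(F)$ all these factors equal $2$. If $g$ has order $p$, each factor
is $1-\zeta$ times a unit of $\Z[\zeta]$. Replacing $g$ by $g^k$ leaves the
bundles $N_a$ unchanged and replaces $z_a$ by $z_a^k$.
\end{proof}

\section{Gaussian integrals}
\label{gaussian}

Let $s_1,\dots,s_D$ be the coordinates on $\C^D$. Let $P$ be a polynomial of
degree at most $4d$ in their real and imaginary parts, and assume that
$P\geq0$ everywhere. For a diagonal Hermitian form
$Q=\sum\lambda_j|s_j|^2$ with all $\lambda_j>0$, put
$$\calI(Q)=\int_{\C^D}e^{-Q}P,$$
the integral being taken with respect to Lebesgue measure. The constants in
the next proposition do not depend on $D$. This matters because we shall let
$D$ tend to infinity.

\begin{proposition}
For two such forms $Q$, $Q'$ and $0<t<1$ we have
\begin{equation}
\calI(tQ+(1-t)Q')\leq\calI(Q)^t\,\calI(Q')^{1-t}.
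\label{holder}
\end{equation}
For every $j$ and every $\eta>0$ we have
\begin{eqnarray}
\calI(Q+\eta|s_j|^2)&\leq&\frac{(d+1)\lambda_j}{\eta}\;\calI(Q),
\label{upper}\\
\calI(Q+\eta|s_j|^2)&\geq&\left(1+\frac\eta{\lambda_j}\right)^{-(4d+2)}\calI(Q).
\label{lower}
\end{eqnarray}
\label{gauss}
\end{proposition}

\begin{proof}
The first statement is H\"older's inequality.

For the other two, integrate first over the remaining coordinates and over
the argument of $s_j$. As a function of $\lambda=\lambda_j$ the integral
becomes
$$\Phi(\lambda)=\int_0^\infty e^{-\lambda\rho}f(\rho)\,d\rho,
\qquad\rho=|s_j|^2,$$
where $f$ is a polynomial of degree at most $2d$ which is non-negative on
$[0,\infty)$. Every such polynomial can be written as
\begin{equation}
f(\rho)=|A(\rho)|^2+\rho\,|B(\rho)|^2
\label{squares}
\end{equation}
with complex polynomials $A$ and $B$ of degrees at most $d$ and $d-1$
\cite[\S1.21]{szego}. We use the Laguerre polynomials $L^{(\alpha)}_k$, which
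are orthogonal for the weight $\rho^\alpha e^{-\rho}$ \cite[\S5.1]{szego}.

The polynomials $L_k^{(0)}$ are orthonormal and take the value $1$ at $0$.
Expanding $A$ in them and applying the Cauchy--Schwarz inequality, we get
$$f(0)=|A(0)|^2\leq(d+1)\int_0^\infty e^{-\rho}|A|^2d\rho
\leq(d+1)\int_0^\infty e^{-\rho}f\,d\rho.$$
Apply this to the polynomial $\rho\mapsto f(\rho_0+\rho/\lambda)$, where
$\rho_0\geq0$. It gives
$$e^{-\lambda\rho_0}f(\rho_0)\leq(d+1)\lambda\int_{\rho_0}^\infty
e^{-\lambda\rho}f\,d\rho\leq(d+1)\lambda\,\Phi(\lambda).$$
Multiplying by $e^{-\eta\rho_0}$ and integrating over $\rho_0$ proves
(\ref{upper}).

In the basis of normalised polynomials $L_k^{(\alpha)}$, multiplication by
$\rho$ is a symmetric tridiagonal matrix. The absolute values of the entries
in row $k$ are $\sqrt{k(k+\alpha)}$, $2k+1+\alpha$ and
$\sqrt{(k+1)(k+1+\alpha)}$, and their sum is at most $4k+2+2\alpha$. This is
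at most $4d+2$ both when $\alpha=0$, $k\leq d$ and when $\alpha=1$,
$k\leq d-1$. The norm of a symmetric matrix is at most its largest absolute
row sum. Applying this to the two terms of (\ref{squares}) gives
$$\int_0^\infty\rho\,e^{-\rho}f\,d\rho\leq(4d+2)\int_0^\infty
e^{-\rho}f\,d\rho.$$
For the polynomial $f(\rho/\lambda)$ this says that
$-\lambda\Phi'(\lambda)\leq(4d+2)\Phi(\lambda)$. So
$\lambda^{4d+2}\Phi(\lambda)$ is non-decreasing, which is (\ref{lower}).
\end{proof}

\section{A positivity theorem}
\label{positivity}

We return to the setting of Subsection~\ref{locus} and fix a point $y\in F$.
Dividing by the volume form, we regard forms of top degree at $y$ as
numbers. Compactness plays no role in the following theorem.

\begin{theorem}
At every point $y\in F$ the Lefschetz form has the following properties.
\begin{enumerate}
\item It is real, non-negative and log-convex on $(0,2\pi)^r$. That is,
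$$0\leq\Lambda(t\theta+(1-t)\theta')\leq
\Lambda(\theta)^t\Lambda(\theta')^{1-t}\qquad(0<t<1).$$
\item $\Lambda(\theta)\geq\Lambda(\bpi)$ for all $\theta$.
\item If $\Lambda(\bpi)=0$, then $\Lambda(\theta)=0$ for all $\theta$, and
the top component of the Todd form of $F$ vanishes at $y$.
\item If $\theta_a=\delta$ and $\theta_b=2\pi-\delta$ for some $a\neq b$,
then
$$\Lambda(\theta)\geq
\left(\frac{\pi}{e\,(4d+2)(d+1)\,\delta}\right)^2\Lambda(\bpi).$$
\end{enumerate}
\label{positive}
\end{theorem}

\begin{proof}
We first write $\Lambda(\theta)$ as a limit of Gaussian integrals. Euler's
products for the cosine and the hyperbolic sine give
\begin{eqnarray*}
2\sin\frac{\theta-ix}2&=&2\prod_{k\geq0}
\frac{(\theta+2\pi k-ix)(2\pi-\theta+2\pi k+ix)}{(2k+1)^2\pi^2},\\
\frac{\sinh(x/2)}{x/2}&=&\prod_{k\geq0}
\frac{(2\pi+2\pi k-ix)(2\pi+2\pi k+ix)}{(2k+2)^2\pi^2}.
\end{eqnarray*}
Let $\Lambda_T(\theta)$ be defined as in Definition~\ref{form}, but with both
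products restricted to $0\leq k<T$. The products converge locally uniformly
in $x$, so their Taylor coefficients converge. Hence
$\Lambda_T(\theta)\rightarrow\Lambda(\theta)$ as $T\rightarrow\infty$.

If $x$ is a Hermitian endomorphism of a Hermitian vector space $W$ and
$\lambda>0$, then
$$\det(\lambda\mp ix)^{-1}=\pi^{-\dim W}\int_W
e^{-\lambda|v|^2\pm i\langle xv,v\rangle}\,dv.$$
The two sides have the same Taylor expansion in the entries of $x$. So the
identity remains true when the entries are $2$-forms, since these commute
and are nilpotent.

We apply this to every factor of $\Lambda_T(\theta)$. The variables of
integration are $2T$ vectors
$$v=(v_k^+,v_k^-)_{0\leq k<T},\qquad v_k^\pm\in T_yX.$$
Write $v_{k,0}^\pm$ for their components in $T_yF$, and $v_{k,a}^\pm$ for
their components in $N_a$. Put
\begin{eqnarray*}
\beta(v)&=&\sum_k\left(\langle xv_k^+,v_k^+\rangle-
\langle xv_k^-,v_k^-\rangle\right),\\
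Q_\theta(v)&=&\sum_k(2\pi+2\pi k)\left(|v^+_{k,0}|^2+|v^-_{k,0}|^2\right)\\
&&+\sum_k\sum_{a=1}^r\left((\theta_a+2\pi k)|v^+_{k,a}|^2+
(2\pi-\theta_a+2\pi k)|v^-_{k,a}|^2\right).
\end{eqnarray*}
The top component of $e^{i\beta(v)}$ is
$$P(v)=\frac{(-1)^d\beta(v)^{2d}}{(2d)!}.$$
This is a polynomial of degree at most $4d$ in $v$. It does not depend on
$\theta$, and it is non-negative by Lemma~\ref{pfaffian}. Choose an
orthonormal basis of $T_yX$ consisting of eigenvectors of $g$. In the
resulting coordinates all the $Q_\theta$ are diagonal, and in the notation of
Section~\ref{gaussian}
\begin{equation}
\Lambda_T(\theta)=c_T\,\calI(Q_\theta),
\label{representation}
\end{equation}
with a constant $c_T>0$ independent of $\theta$.

Let $\tau$ exchange $v_k^+$ and $v_k^-$ for all $k$. It changes the sign of
$\beta$, so it preserves $P$. Thus $\calI(Q\circ\tau)=\calI(Q)$ for every
$Q$, and (\ref{holder}) gives
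\begin{equation}
\calI(Q)\geq\calI\left(\tfrac12(Q+Q\circ\tau)\right).
\label{symmetry}
\end{equation}
Note also that $\frac12(Q_\theta+Q_\theta\circ\tau)=Q_\bpi$. We can now prove
the four statements.

\medskip
1. The form $Q_\theta$ is an affine function of $\theta$. So the statement
holds for $\Lambda_T$ by (\ref{representation}) and (\ref{holder}), and we
let $T\rightarrow\infty$.

\medskip
2. Apply (\ref{symmetry}) to $Q_\theta$ and let $T\rightarrow\infty$.

\medskip
3. The cube $(0,2\pi)^r$ is open. Hence each of its points has the form
$t\bpi+(1-t)\theta'$ with $0<t<1$ and $\theta'$ in the cube, and the first
statement shows that $\Lambda$ vanishes identically. By analytic
continuation $\Lambda(z,\dots,z)=0$ for all $z\in\C\setminus2\pi\Z$. Multiply
by $(2\sin(z/2))^{\rank N}$ and let $z\rightarrow+i\infty$. Then
$$\frac{\sin(z/2)}{\sin((z-ix_a)/2)}\longrightarrow e^{x_a/2},$$
and by (\ref{traces}) the limit of the whole expression is the top component
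of the Todd form of $F$. So this component vanishes.

\medskip
4. Choose one of our basis vectors in $N_a$ and one in $N_b$. Let $s_1$ be
the coordinate of $v_0^+$ along the first, and $s_2$ the coordinate of
$v_0^-$ along the second. Put $s_3=s_1\circ\tau$ and $s_4=s_2\circ\tau$.
These are four distinct coordinates. In $Q_\theta$ both $|s_1|^2$ and
$|s_2|^2$ have coefficient $\delta$, while in $Q_\bpi$ all four have
coefficient $\pi$. We apply (\ref{upper}) twice, then (\ref{symmetry}), and
then (\ref{lower}) four times. For any $\eta>0$ this gives
\begin{eqnarray*}
\left(\frac{(d+1)\delta}{\eta}\right)^2\calI(Q_\theta)
&\geq&\calI\left(Q_\theta+\eta|s_1|^2+\eta|s_2|^2\right)\\
&\geq&\calI\Big(Q_\bpi+\frac\eta2\sum_{j=1}^4|s_j|^2\Big)\\
&\geq&\left(1+\frac\eta{2\pi}\right)^{-4(4d+2)}\calI(Q_\bpi).
\end{eqnarray*}
Take $\eta=\pi/(4d+2)$, so that the last factor in front of $\calI(Q_\bpi)$
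is at least $e^{-2}$. This proves the inequality for $\Lambda_T$, and we let
$T\rightarrow\infty$.
\end{proof}

\begin{definition}
A compact component $F$ is {\em essential} if $w(F)\neq0$.
\end{definition}

\begin{corollary}
Let $F$ be compact. If $F$ is essential, then
$$\ell(F,g)\geq w(F)\geq4^{-n}.$$
If $F$ is not essential, then $\ell(F,g)=0$ and $\chi(F,\calO_F)=0$.
\label{essential}
\end{corollary}

\begin{proof}
By Theorem~\ref{positive} we have $\ell(F,g)\geq w(F)\geq0$, and by
Lemma~\ref{integral} the number $4^nw(F)$ is an integer. If $w(F)=0$, then
the continuous non-negative form $\Lambda(\bpi)$ vanishes at every point,
and the third statement of the theorem applies.
\end{proof}

\section{Fixed points and singular points}
\label{points}

For isolated points we need an estimate of a trigonometric sum. The use of
the Fej\'er kernel in its proof is taken from Atkinson \cite{atkinson}.

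\begin{lemma}
There is an absolute constant $C_0$ with the following property. Put
$H=\lceil n\log(2n)\rceil+1$. Let $\Gamma\subset Sp(n)$ be a cyclic group of
order $m\geq H$ acting freely on $\C^{2n}\setminus\{0\}$. Then
$$\max_{\gamma\neq1}\frac1{\det(1-\gamma)}\geq\frac{m^2}{C_0H^2}
\qquad\mbox{and}\qquad
\sum_{\gamma\neq1}\frac1{\det(1-\gamma)}\geq\frac{m^2}{4C_0H}.$$
\label{fejer}
\end{lemma}

\begin{proof}
The eigenvalues $z_1^{\pm1},\dots,z_n^{\pm1}$ of a generator $\gamma$ are
primitive $m$-th roots of unity. We choose $\gamma$ so that
$z_1=e^{2\pi i/m}$. Then $\det(1-\gamma^k)=\prod_j|1-z_j^k|^2$.

For $0<k<H$ put $c_k=1-k/H$. These weights have sum $(H-1)/2$. Since the
Fej\'er kernel is non-negative, $\sum_kc_k\cos k\phi\geq-1/2$ for all real
$\phi$. With $t=1-1/H$ and $z=e^{i\phi}$ it follows that
$$\sum_kc_k\log|1-tz^k|^2=-2\sum_{l\geq1}\frac{t^l}l\sum_kc_k\cos kl\phi
\leq\sum_{l\geq1}\frac{t^l}l=\log H.$$
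Now $t|1-z^k|^2\leq|1-tz^k|^2$ and $\log(1/t)\leq1/(H-1)$. Therefore
$$\sum_kc_k\log|1-z^k|^2\leq\log H+\tfrac12.$$

We use this for $z_2,\dots,z_n$, and for $z_1$ we use
$|1-z_1^k|\leq2\pi H/m$. The geometric mean of the numbers
$\det(1-\gamma^k)$, $0<k<H$, with weights $c_k$, is then at most
$$\left(\frac{2\pi H}m\right)^2\exp\frac{(n-1)(2\log H+1)}{H-1}.$$
By the choice of $H$ the exponential is bounded independently of $n$. So the
weighted arithmetic mean of the numbers $1/\det(1-\gamma^k)$ is at least
$m^2/(C_0H^2)$, for an absolute constant $C_0$. This gives the first
inequality. The second follows because $c_k\leq1$ and $\sum c_k\geq H/4$.
\end{proof}

\paragraph{\it Proof of Theorem~\ref{fixed}.}
The first statement follows from Corollary~\ref{essential} and (\ref{sum}).

Suppose that $g$ has prime order $p$. All the $g^k$ with $0<k<p$ have the
same fixed locus. Let $F$ be an essential component. The numbers
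$\ell(F,g^k)$ are positive, and $1-\zeta$ has norm $p$. So by
Lemma~\ref{integral} the number $p^{2n}\prod_k\ell(F,g^k)$ is a positive
integer. The inequality of arithmetic and geometric means gives
$$\frac1{p-1}\sum_{k=1}^{p-1}\ell(F,g^k)\geq p^{-2n/(p-1)}.$$
By (\ref{sum}) the left hand sides add up to $n+1$. This proves the second
statement.

Finally let $y$ be an isolated fixed point. Since all terms of (\ref{sum})
are non-negative, $1/\det(1-g^k\mid T_yX)\leq n+1$ for $0<k<p$. By
Lemma~\ref{fejer} either $p<H$ or $p^2\leq C_0H^2(n+1)$. This proves the
third statement. $\square$

\paragraph{\it Proof of Theorem~\ref{orbifold}.}
Theorem~\ref{positive} applies in each chart, also to $g=1$. So every term
of (\ref{kawasaki}) is non-negative. Keeping only the terms of dimension
zero which lie over isolated singular points $y$, we obtain
\begin{equation}
\sum_y\frac1{|\Gamma_y|}\sum_{1\neq\gamma\in\Gamma_y}\frac1{\det(1-\gamma)}
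\leq\chi(Y,\calO_Y).
\label{singular}
\end{equation}
Here $0<\det(1-\gamma)\leq4^n$. So each $y$ contributes at least
$\frac12\cdot4^{-n}$, which bounds the number of points.

For the local groups we use a theorem of Zassenhaus \cite[Theorems 18.2 and
18.6]{passman}: a finite linear group acting freely on the non-zero vectors
has a subgroup of index at most $240$ all of whose Sylow subgroups are
cyclic. Such a subgroup is a semidirect product
$\langle\alpha\rangle\rtimes\langle\gamma\rangle$ of cyclic groups of
coprime orders. Let $k$ be the order of the automorphism of
$\langle\alpha\rangle$ induced by $\gamma$. The characters of
$\langle\alpha\rangle$ occurring in $\C^{2n}$ are faithful, so $\gamma$
permutes them in orbits of length $k$. Hence $k\leq2n$. The subgroup
generated by $\alpha$ and $\gamma^k$ is cyclic. So $\Gamma_y$ has a cyclic
subgroup of order $m\geq|\Gamma_y|/(480n)$.

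If $m<H$, then $|\Gamma_y|\leq480nH$. This suffices, because
$\chi(Y,\calO_Y)$ is a positive integer by (\ref{singular}). If $m\geq H$,
then (\ref{singular}) and Lemma~\ref{fejer} give
$$\chi(Y,\calO_Y)\geq\frac{m^2}{4C_0H\,|\Gamma_y|}
\geq\frac{|\Gamma_y|}{4C_0H\,(480n)^2},$$
which is the required bound. $\square$

\section{Proof of Theorem~\ref{main}}
\label{proof}

Let $X$, $G$ and $M$ be as in Theorem~\ref{main}. By Lemma~\ref{projective}
we may assume that $X$ is projective. We bound in turn the orders of the
elements, of the Abelian $p$-subgroups and of the Sylow subgroups of $G$.

\begin{proposition}
Every $g\in G$ has order at most $M^n$. If the order is a prime power, it is
at most $M$.
\label{order}
\end{proposition}

\begin{proof}
Let $g\neq1$. By (\ref{sum}) and Corollary~\ref{essential} the fixed locus of
$g$ has an essential component $F$. Its dimension $2d$ satisfies
$d\leq n-1$.

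Let $m\geq3$ be the order of an eigenvalue of $g$ on the normal bundle of
$F$. For a suitable generator $h$ of $\langle g\rangle$ this eigenvalue
becomes $e^{2\pi i/m}$. Then $F$ is also a component of the fixed locus of
$h$, and both $\delta=2\pi/m$ and $2\pi-\delta$ occur among the angles
$\theta_a(h)$. All terms of (\ref{sum}) for $h$ are non-negative. So the
fourth statement of Theorem~\ref{positive} and Corollary~\ref{essential} give
$$n+1\geq\ell(F,h)\geq\left(\frac m{2e\,(4d+2)(d+1)}\right)^2w(F)
\geq\left(\frac m{8e\,n^2}\right)^24^{-n}.$$
Hence $m\leq8e\,n^2\sqrt{n+1}\;2^n\leq M$.

Thus at a point $y\in F$ every eigenvalue of $g$ has order at most $M$. An
isometry of $X$ fixing $y$ is determined by its differential at $y$. So the
order of $g$ is the least common multiple of the orders of the eigenvalues,
and these come in $n$ inverse pairs. Both claims follow.
\end{proof}

The next lemma is a standard type of fixed point theorem for diagonalisable
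groups (cf.\ \cite{haution}). We include the short proof.

\begin{lemma}
Let $A$ be a finite Abelian $p$-group acting on a smooth complex projective
variety $V$, and let $p^k$ be the smallest cardinality of an orbit. Then
$p^k$ divides every Chern number of $V$.
\label{orbits}
\end{lemma}

\begin{proof}
The group $A$ acts on the bundle $V'$ of complete flags in $TV$, and every
orbit in $V'$ has cardinality divisible by $p^k$. By the splitting principle,
each Chern number of $V$ is an integral combination of intersection numbers
of $A$-equivariant line bundles on $V'$. It is enough to show that each of
these is the degree of an $A$-invariant zero-cycle.

This follows by induction if we show that $c_1(L)\cap Z$ is represented by an
invariant cycle whenever $L$ is equivariant and the cycle $Z$ is invariant.
We may assume that $Z$ is the sum of the distinct translates of one
irreducible subvariety $W$. The stabiliser $A_W$ of $W$ is finite Abelian, so
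it has an eigenvector $s$ in the complex vector space of rational sections of
$L|_W$. The divisor of $s$ is $A_W$-invariant. The sum of its translates over
$A/A_W$ is the required cycle.
\end{proof}

\begin{proposition}
Every Abelian $p$-subgroup $A\subset G$ has order at most $M^{n+2}$ and is
generated by at most $4n$ elements.
\label{abelian}
\end{proposition}

\begin{proof}
The Todd polynomial of degree $2n$ has denominator
$\prod_ll^{\lfloor2n/(l-1)\rfloor}$, the product being over all primes $l$
\cite[Lemma 1.7.3]{hirzebruch}. The Todd genus of $X$ is $n+1$. So by
Lemma~\ref{orbits} there is a point $y\in X$ whose stabiliser $A_y$ has index
at most
$$(n+1)\,p^{\lfloor2n/(p-1)\rfloor}\leq(n+1)\,4^n.$$
This is at most $M^2$, and also at most $2^{3n}$.

The group $A_y$ acts faithfully and symplectically on $T_yX$. Its characters
there come in $n$ inverse pairs, so it embeds in $(\C^*)^n$. It is therefore
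generated by at most $n$ elements, and by Proposition~\ref{order} its order
is at most $M^n$. Since $A/A_y$ is generated by at most $3n$ elements, the
proposition follows.
\end{proof}

\paragraph{\it Proof of Theorem~\ref{main}.}
The statement about elements is Proposition~\ref{order}.

Let $S$ be a Sylow $p$-subgroup of $G$, and let $A$ be maximal among the
Abelian normal subgroups of $S$. In a finite $p$-group such a subgroup is
its own centraliser, so $S/A$ embeds in $\Aut(A)$. An automorphism of $A$ is
determined by the images of $4n$ generators. So Proposition~\ref{abelian}
gives
$$|S|\leq|A|^{4n+1}\leq M^{(n+2)(4n+1)}\leq M^{15n^2}.$$
By Cauchy's theorem and Proposition~\ref{order}, every prime dividing $|G|$
is at most $M$. Multiplying over these primes we obtain
$|G|\leq M^{15n^2M}$.

For the last assertion we use a theorem of Moret\'o \cite{moreto}: there is
a polynomial $f$ such that, if the order of every element of a finite group
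has at most $k$ distinct prime factors, then the order of the group has at
most $f(k)$ distinct prime factors. By Proposition~\ref{order} we may take
$k=\lceil n\log_2M\rceil$. Hence
$$\log|G|\leq15n^2\,f\left(\lceil n\log_2M\rceil\right)\log M.$$
As $\log M$ grows linearly in $n$, the right hand side is bounded by a
polynomial in $n$. $\square$

\end{document}
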